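\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}\newcommand{\C}{\mathbb C}\newcommand{\T}{\mathbb T}
\newcommand{\D}{\mathbb D}\newcommand{\E}{\mathbb E}\newcommand{\M}{\mathbb M}
\newcommand{\RP}{\mathbb{RP}^2}\newcommand{\mc}{\mathcal}\newcommand{\dd}{\mathrm d}
\newcommand{\bH}{\mathbf H}\newcommand{\bL}{\mathbf L}\newcommand{\tL}{\widetilde{\mathbf L}}
\newcommand{\bD}{\mathbf D}\newcommand{\re}{\operatorname{Re}}\newcommand{\im}{\operatorname{Im}}
\newcommand{\one}[1]{\left\langle #1\right\rangle}
\newcommand{\two}[1]{\left\langle\!\left\langle #1\right\rangle\!\right\rangle}

\title[Bootstrap for non-orientable Liouville CFT]{Conformal bootstrap for non-orientable surfaces in Liouville CFT: the crosscap state and its structure constant}
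\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the conformal bootstrap for Liouville conformal field theory on closed non-orientable surfaces, for all $\gamma\in(0,2)$. One new structure constant appears, the one-point function of the real projective plane. We establish the formula predicted for it by Hikida, which is an exact formula for moments of Gaussian multiplicative chaos on $\RP$. We then show that the amplitude of a M\"obius strip is a convergent integral of crosscap Ishibashi states. It follows that correlation functions are integrals of DOZZ and crosscap constants against one holomorphic conformal block of the orientation double. The proof extends the doubling and scattering methods of Guillarmou, Rhodes and Wu to involutions without fixed points.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A two-dimensional conformal field theory (CFT) whose action does not involve an orientation makes sense on every surface. The conformal bootstrap predicts that its correlation functions are determined by a few structure constants, attached to the simplest surfaces. For closed orientable surfaces, the three-point function of the sphere suffices. Boundaries bring in the correlation functions of the disk. Non-orientable surfaces require exactly one more function: the one-point function of the real projective plane $\RP$, or \emph{crosscap structure constant} \cite{Ish,FPS}.

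Liouville CFT is the theory with action
\[
S_{\rm L}(\phi,g)=\frac1{4\pi}\int_\Sigma\big(|d\phi|_g^2+QK_g\phi+4\pi\mu e^{\gamma\phi}\big)\,\dd{\rm v}_g,
\qquad \gamma\in(0,2),\quad \mu>0,\quad Q=\frac\gamma2+\frac2\gamma,
\]
where $K_g$ is the scalar curvature. Its crosscap structure constant was predicted in 2002 by Hikida \cite{Hik}, using Teschner's method of degenerate fields \cite{Tes}. The formula is a basic input for unoriented non-critical strings \cite{Nak1}. Recent work in physics includes a semiclassical test of it \cite{Nak2} and a study of the theory on arbitrary surfaces through crossing kernels \cite{CER}.

In mathematics, the theory was constructed in \cite{DKRV,GRV}. The DOZZ formula for the three-point function was proved in \cite{KRV1,KRV2}, and the bootstrap on closed Riemann surfaces in \cite{GKRV1,GKRV2}. The structure constants of the disk were obtained in \cite{ARS,ARSZ}. Guillarmou, Rhodes and Wu \cite{GRW} recently proved the bootstrap for bordered Riemann surfaces. Their argument rests on scattering theory and on a rigorous form of Cardy's doubling trick \cite{Car}: the Ward identities of a surface are those of the holomorphic half of its double. All these results concern orientable surfaces. To our knowledge, neither Hikida's formula nor a bootstrap formula on a non-orientable surface has been proved before.

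We prove both. A closed non-orientable surface is also the quotient of a Riemann surface by an antiholomorphic involution, now without fixed points, and the doubling argument of \cite{GRW} can be adapted to it. Two difficulties remain. The new structure constant has to be computed, and the amplitude of the M\"obius strip does not belong to the Hilbert space.

\subsection{Statement of the main results}

Let $\vartheta(x,y)$ be the angle between two lines $x,y\in\RP$. Let $X$ be the centred Gaussian field with covariance
\[
G(x,y)=\log\frac2{\sin\vartheta(x,y)},
\]
and let $M$ be its multiplicative chaos with parameter $\gamma$, normalised so that $\E M$ is the uniform measure of mass $\pi/2$. Fix a point $0\in\RP$ and set, for $0<u<4/\gamma^2$ and $\alpha=Q-\gamma u$,
\begin{equation}\label{defU}
m(u):=\E\Big[\Big(\int_{\RP}e^{\gamma\alpha G(0,x)}M(\dd x)\Big)^u\Big],\qquad
U(\alpha):=\gamma^{-1}\mu^u\,\Gamma(-u)\,m(u).
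\end{equation}
Up to a normalisation independent of $\alpha$ and $\mu$, the function $U$ is the Liouville one-point function of $\RP$ (Subsection \ref{sub:rp2}). Write $l(z)=\Gamma(z)/\Gamma(1-z)$ and $b=\gamma/2$.

\begin{theorem}[\textbf{Crosscap structure constant}]\label{th:U}
For every $\gamma\in(0,2)$,
\begin{equation}\label{hikida}
U(\alpha)=\frac4\gamma\Big(\pi\mu\,l(\tfrac{\gamma^2}4)\Big)^{\frac{Q-\alpha}\gamma}
\Gamma\Big(\frac{\gamma\alpha}2-\frac{\gamma^2}4\Big)\Gamma\Big(\frac{2(\alpha-Q)}\gamma\Big)
\cos\frac{\pi\gamma(\alpha-Q)}4\,\cos\frac{\pi(\alpha-Q)}\gamma .
\end{equation}
Equivalently, for $0<u<4/\gamma^2$,
\begin{equation}\label{moments}
m(u)=2\pi\Big(\frac{\pi\,l(b^2)}{4^{1+b^2}}\Big)^u\frac{\Gamma(1-b^2u)}{\Gamma(\frac12+u)\,\Gamma(\frac12+b^2u)} .
\end{equation}
\end{theorem}

Next, let $\mc H$ be the Hilbert space of the theory, $c$ the zero mode and $c_-=\min(c,0)$. Let $\Psi_{\alpha,\nu,\tilde\nu}$ be the generalised eigenstates of the Hamiltonian and $F_\alpha$ the Shapovalov form (Subsection \ref{sub:H}). Put
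\begin{equation}\label{defI}
I_n(p):=\sum_{|\nu|=|\tilde\nu|=n}F_{Q+ip}^{-1}(\nu,\tilde\nu)\,\Psi_{Q+ip,\nu,\tilde\nu}.
\end{equation}
We denote by $\mc C_t$ the normalised amplitude of the flat M\"obius strip of half-width $t$.

\begin{theorem}[\textbf{Spectral resolution of the crosscap state}]\label{th:state}
For every $t>0$,
\begin{equation}\label{state}
\mc C_t=\frac1{2\pi}\int_0^\infty U(Q-ip)\sum_{n\geq0}(-1)^ne^{-2t(\Delta_{Q+ip}+n)}I_n(p)\,\dd p ,
\end{equation}
with $U$ given by \eqref{hikida}. The sum and the integral converge absolutely in $e^{-\delta c_-}\mc H$ for every $\delta>0$.
\end{theorem}

The last result is stated informally here, and precisely in Theorem \ref{th:full}.

\begin{theorem}[\textbf{Conformal bootstrap}]\label{th:intro}
Let $\gamma\in(0,2)$. Cut a closed non-orientable surface with marked points along $L$ circles into $k$ M\"obius strips and into pairs of pants, a marked point counting as an end. If each pair of pants satisfies the Seiberg bounds, then
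\[
\Big\langle\prod_iV_{\alpha_i}(x_i)\Big\rangle_{\Sigma,g}
=\frac{C_{\rm gluing}}{(2\pi)^L}\int_{\R_+^L}C_{\Sigma,g}(\boldsymbol\alpha,{\bf p})
\prod_{\rm pants}C^{\rm DOZZ}_{\gamma,\mu}\ \prod_{i=1}^kU(Q-ip_i)\ \mc F^{\#}_{\bf p}(\boldsymbol\alpha)\,\dd{\bf p}.
\]
Here $C_{\Sigma,g}$ is an explicit metric factor and $\mc F^\#_{\bf p}$ is the holomorphic conformal block of the orientation double of $\Sigma$.
\end{theorem}

\begin{remark}
The derivation of \eqref{hikida} in physics, like the proof of the DOZZ formula in \cite{KRV2}, uses two degenerate fields, of weights $-\gamma/2$ and $-2/\gamma$. On $\RP$ the second is not available probabilistically. Indeed, the moment defining $\langle V_\alpha V_{-2/\gamma}\rangle$ is finite only if $Q-\alpha>2/\gamma$ and $Q-\alpha<2/\gamma$. We replace it by scattering theory.
\end{remark}

The proof has the following parts:
\begin{itemize}
\item the resolvent representation of the eigenstates continues $U$ to a vertical strip, with a growth bound and a reflection relation (Section \ref{sec:scat});
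\item the field of weight $-\gamma/2$ determines $U$ up to a periodic factor, and the growth bound forces this factor to be constant (Section \ref{sec:U});
\item vector fields on the double which commute with the involution give the Ward identities of the crosscap, as in \cite[Section 9]{GRW}, and these lead to Theorem \ref{th:state} (Section \ref{sec:ward});
\item Segal gluing gives the bootstrap formula (Section \ref{sec:boot}).
\end{itemize}
The closest precedent for Theorem \ref{th:state} is Wu's computation of the matrix elements of the boundary state \cite{Wu}. There the zero mode is made integrable by differentiating in the boundary cosmological constant. A crosscap has no such parameter.

\subsection{Applications and further directions}

Section \ref{sec:special} treats the two-point function of $\RP$ and the one-point function of the Klein bottle. As in \cite{GKRV2,GRW}, we obtain convergence of the conformal blocks for almost every ${\bf p}$. We only consider closed surfaces, but \eqref{state} concerns a single vector, which can also be paired with the bordered building blocks of \cite{GRW}. It would be natural to look for a non-orientable extension of the modular functor of \cite{BGKRX}.

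\medskip
\textbf{Notation list.}
\begin{itemize}
\item $b=\gamma/2$, $c_{\rm L}=1+6Q^2$, $\Delta_\alpha=\frac\alpha2(Q-\frac\alpha2)$.
\item $\D$ and $\T$ are the unit disk and circle, $x^*=-1/\bar x$, and $o(e^{i\theta})=e^{-i\theta}$.
\item $\nu,\tilde\nu$ are Young diagrams, and $d_n$ is the number of diagrams of size $n$.
\item For a function $\mc A$ of the boundary field, $\mc A(F):=\int\mc AF\,\dd\mu_0$. This pairing is bilinear.
\end{itemize}

\section{Background and notations}

\subsection{Surfaces}

Surfaces are compact and connected, and need not be orientable. A \emph{cut} is a two-sided simple closed curve in the interior. Cuts and boundary circles are parametrised by $\T$. A metric is \emph{admissible} if it has the form $\dd s^2+\dd\theta^2$ in a collar of each of them, $e^{i\theta}$ being the parameter.

We write $\RP=\hat\C/(x\sim x^*)$, with fundamental domain $\D$ and round metric $\hat g=|\dd x|^2/(1+|x|^2)^2$. In this coordinate
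\begin{equation}\label{G}
G(x,y)=-\log\frac{|x-y|\,|1+x\bar y|}{(1+|x|^2)(1+|y|^2)} .
\end{equation}
The flat M\"obius strip is $\M_t=\{e^{-t}\leq|x|\leq e^t\}/(x\sim x^*)$, with metric $g_{\mathbb A}=|\dd x|^2/|x|^2$ and boundary parametrisation $e^{-t+i\theta}$. We set $q=e^{-2t}$.

\subsection{Gaussian multiplicative chaos}

For a field $\phi$ with logarithmic covariance, let $\phi_\epsilon$ be its average on geodesic circles of radius $\epsilon$. The chaos $M^g_\gamma(\phi,\cdot)$ is the limit of $\epsilon^{\gamma^2/2}e^{\gamma\phi_\epsilon}\dd{\rm v}_g$, and it is multiplied by $e^{\gamma Q\omega/2}$ when $g$ is replaced by $e^\omega g$. The insertion $V_\alpha(x)$ stands for $\epsilon^{\alpha^2/2}e^{\alpha\phi_\epsilon(x)}$, the limit being taken outside the expectation.

We use the following standard facts \cite{RV,DKRV}. Let $Z$ be the integral of $\prod_id(x,x_i)^{-\gamma\alpha_i}$ against the chaos over a ball, with $\alpha_i<Q$. Then
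\begin{equation}\label{mom}
\E[Z^a]<\infty\quad\text{for all real }a<\min\big(4/\gamma^2,\ \min_i2(Q-\alpha_i)/\gamma\big).
\end{equation}
Suppose that the ball has radius $r\le 1$ and contains the $x_i$, at mutual distances comparable to $r$. Then scaling and Kahane's inequality give, for such $a>0$,
\begin{equation}\label{scal}
\E[Z^a]\leq Cr^{\gamma(Q-\sum_i\alpha_i)a-\gamma^2a^2/2}.
\end{equation}

\subsection{The Hamiltonian and its spectral resolution}\label{sub:H}

Let $\mathbb P_\T$ be the law of the centred Gaussian field $\varphi$ on $\T$ with covariance $-\log|e^{i\theta}-e^{i\theta'}|$. Let $\mu_0=\dd c\otimes\mathbb P_\T$ be the law of $\tilde\varphi=c+\varphi$, and $\mc H=L^2(\mu_0)$. The free Hamiltonian is $\bH^0=-\frac12\partial_c^2+\frac{Q^2}2+{\bf P}$. The Ornstein--Uhlenbeck operator ${\bf P}$ has spectrum $\{0,1,2,\dots\}$, with finite multiplicities. The Liouville Hamiltonian $\bH$ is defined by
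\begin{equation}\label{FK}
e^{-\tau\bH}F(c,\varphi)=e^{-Q^2\tau/2}\,\E_\varphi\big[F(c+B_\tau,\varphi_\tau)e^{-\mu e^{\gamma c}M_\tau}\big].
\end{equation}
Here $B$ is a Brownian motion, $(\varphi_s)$ is the independent process generated by ${\bf P}$, and $M_\tau$ is the chaos mass of $B_s+\varphi_s(\theta)$ on $[0,\tau]\times\T$. Let $\mc D$ be the form domain of $\bH$ and $\mc D'$ its dual.

The next statement collects results of \cite{GKRV1,BGKRV,GKRV2}. They are reviewed in \cite[Sections 6--8, 10.3 and Appendix B]{GRW}.

\begin{proposition}\label{known}
\begin{enumerate}
\item For $\tau>0$ and $\delta\in\R$, the map $e^{-\tau\bH}:e^{\delta c_-}\mc D'\to e^{\delta c_-}\mc D$ is bounded. For $\delta>0$, the operator $e^{-\tau\bH}e^{\delta c_-}$ is Hilbert--Schmidt on $\mc H$.
\item The Virasoro generators $\bL_n,\tL_n$ are bounded from $e^{\delta c_-}\mc D$ to $e^{\delta c_-}\mc D'$. Complex conjugation exchanges $\bL_n$ and $\tL_n$, and so does the map $\varphi\mapsto\varphi\circ o$. For $n\ne0$, both anticommute with the rotation by $\pi/n$, and $[\bL_n,w(c)]=iw'(c){\bf A}_n$, where ${\bf A}_n$ is a creation or annihilation operator acting on $\varphi$. A similar formula holds for $\tL_n$.
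\item There are states $\Psi_{\alpha,\nu,\tilde\nu}=\bL_{-\nu}\tL_{-\tilde\nu}\Psi_\alpha$, holomorphic in $|\re\alpha-Q|<\delta$ with values in $e^{-\delta c_-}\mc D$, for every $\delta>0$. They are eigenstates of $\bH$ with eigenvalue $2\Delta_\alpha+|\nu|+|\tilde\nu|$. On their span, $\bL_n$ and $\tL_n$ are commuting highest weight representations with central charge $c_{\rm L}$, weight $\Delta_\alpha$ and Shapovalov form $F_\alpha$. For real $\alpha<Q$,
\begin{equation}\label{Psi}
\Psi_\alpha=e^{(\alpha-Q)c}\,\E_\varphi\Big[\exp\Big(-\mu e^{\gamma c}\int_\D|x|^{-\gamma\alpha}M_\gamma(X_\D+P\varphi,\dd x)\Big)\Big],
\end{equation}
where $X_\D$ is the Dirichlet free field and $P\varphi$ the harmonic extension.
\item One has $\Psi_{\alpha,\nu,\tilde\nu}=R(\alpha)\Psi_{2Q-\alpha,\nu,\tilde\nu}$, where
\[
R(Q-\gamma u)=-\big(\pi\mu\,l(b^2)\big)^{2u}\,\frac{\Gamma(-2b^2u)\Gamma(-2u)}{\Gamma(2b^2u)\Gamma(2u)} .
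\]
In particular $R(Q)=-1$, so that $\Psi_{Q,\nu,\tilde\nu}=0$.
\item For $A,A'\in e^{\delta c_-}\mc H$ with $\delta>0$, summing over $|\nu|=|\nu'|$ and $|\tilde\nu|=|\tilde\nu'|$,
\begin{equation}\label{planch}
\int AA'\dd\mu_0=\frac1{2\pi}\int_0^\infty\sum A(\overline{\Psi_{Q+ip,\nu,\tilde\nu}})\,A'(\Psi_{Q+ip,\nu',\tilde\nu'})\,F^{-1}_{Q+ip}(\nu,\nu')F^{-1}_{Q+ip}(\tilde\nu,\tilde\nu')\,\dd p .
\end{equation}
\end{enumerate}
\end{proposition}

From (2) and \eqref{Psi} we get, for real $p$,
\begin{equation}\label{conj}
\overline{\Psi_{Q+ip,\nu,\tilde\nu}}=\Psi_{Q-ip,\tilde\nu,\nu},\qquad
\Psi_{\alpha,\nu,\tilde\nu}(\tilde\varphi\circ o)=\Psi_{\alpha,\tilde\nu,\nu}(\tilde\varphi).
\end{equation}

\begin{lemma}\label{lem:FK}
If $w$ is $1$-Lipschitz, then $\|[w(c),e^{-\tau\bH}]\|\leq\sqrt\tau$. Moreover there is $\epsilon>0$ such that $e^{-\bH}-e^{-\bH^0}$ is bounded from $e^{-\delta c_-}\mc H$ to $e^{(\epsilon-\delta)c_-}\mc H$ for all $\delta$.
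\end{lemma}

\begin{proof}
By \eqref{FK}, $|[w,e^{-\tau\bH}]F|\leq\E_\varphi[|B_\tau||F|(c+B_\tau,\varphi_\tau)]$, which gives the first claim.

For the second, note that $M_1\leq e^{\gamma\sup_{[0,1]}B}M'$, where $M'$ is integrable and depends only on $(\varphi_s)$. Hypercontractivity gives $\|f(\varphi_0)f'(\varphi_1)\|_r\leq\|f\|_2\|f'\|_2$ for $r=2/(1+e^{-1})>1$. For the conjugate exponent, $\|1-e^{-xM'}\|_{r'}\leq Cx^{1/r'}$. Condition on $B$ and apply H\"older's inequality. With $\epsilon=\gamma/r'$ we obtain
\[
\|(e^{-\bH}-e^{-\bH^0})F(c,\cdot)\|_{2}\leq Ce^{\epsilon c_-}\E\big[e^{\epsilon\sup_{[0,1]}B}\|F(c+B_1,\cdot)\|_2\big],
\]
and we conclude by Minkowski's inequality in $c$.
\end{proof}

\section{Liouville amplitudes and Segal gluing without orientation}

\subsection{Correlation functions and amplitudes}

The definitions of \cite{GRV,GKRV2} make sense on any surface $S$. For distinct interior points $x_i$ and weights $\alpha_i<Q$, put
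\[
\mc W(\phi)=\prod_iV_{\alpha_i}(x_i)\,\exp\Big(-\frac Q{4\pi}\int_SK_g\phi\,\dd{\rm v}_g-\mu M^g_\gamma(\phi,S)\Big).
\]
If $S$ is closed and $\sum_i\alpha_i>Q\chi(S)$, the correlation function is
\[
\Big\langle\prod_iV_{\alpha_i}(x_i)\Big\rangle_{S,g}=\mc A_S:=\Big(\frac{{\rm v}_g(S)}{\det{}'\Delta_S}\Big)^{1/2}\int_\R\E[\mc W(c+X_g)]\,\dd c,
\]
where $X_g$ is the free field with zero mean. If $S$ has a boundary and $g$ is admissible, the amplitude is
\begin{equation}\label{amp}
\mc A_S(\tilde{\boldsymbol\varphi}):=\det(\Delta_S)^{-1/2}\,e^{-\frac12(\tilde{\boldsymbol\varphi},(\bD_S-\bD)\tilde{\boldsymbol\varphi})}\,\E[\mc W(X_{g,\rm D}+P\tilde{\boldsymbol\varphi})].
\end{equation}
Here $\Delta_S$ and $X_{g,\rm D}$ have Dirichlet conditions, $\bD_S$ is the Dirichlet-to-Neumann map, and $\bD$ is the Fourier multiplier $|n|$. The pairing uses $\dd\theta/2\pi$ on each circle. The operator $\bD_S-\bD$ is smoothing.

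\begin{proposition}\label{glue}
\begin{enumerate}
\item If $g$ is replaced by $e^\omega g$, with $\omega=0$ near $\partial S$, then $\mc A_S$ is multiplied by
$\exp\big(\frac{c_{\rm L}}{96\pi}\int_S(|d\omega|_g^2+2K_g\omega)\dd{\rm v}_g-\sum_i\Delta_{\alpha_i}\omega(x_i)\big)$.
\item Suppose that $L$ disjoint cuts divide $S$ into pieces $S_j$, and that $g$ is admissible. Then
\[
\mc A_S=C\int\prod_j\mc A_{S_j}\,\dd\mu_0^{\otimes L},
\]
where $C>0$ is independent of $\mu$, of the insertions and of the boundary fields. If $S$ is closed, then $C=C_{\rm gluing}:=2^{1-L/2}\pi^{1-L}$.
\end{enumerate}
\end{proposition}

\begin{proof}
These are proved for orientable surfaces in \cite{GRV,GKRV2}. We go through the arguments to see that no orientation is needed.

Statement (1) follows from the Cameron--Martin shift of the field by $Q\omega/2$ and from Polyakov's formula for the determinant. The latter depends only on the local expansion of the heat kernel.

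For (2), the Markov property writes the field as the harmonic extension of its trace on the cuts and on $\partial S$, plus independent Dirichlet fields on the $S_j$. The functional $\mc W$ factorises over the pieces. The trace is Gaussian, with quadratic form $\sum_j(\cdot,\bD_{S_j}\cdot)$. On the cuts, this differs from the form $2(\cdot,\bD\cdot)$ of $\mu_0^{\otimes L}$ by a smoothing operator. The density of the trace is therefore a constant times the product of the Gaussian factors in \eqref{amp} for the $S_j$, divided by that for $S$. This proves the formula.

Now let $S$ be closed. For $\lambda\ge0$, let ${\bf R}(\lambda)$ be the sum of the Dirichlet-to-Neumann maps of $\Delta+\lambda$ on the two sides of the cuts. Let $\Pi$ project on $\ker{\bf R}(0)$, and let $\bD_0$ be the multiplier $\max(1,|n|)$. Up to a factor depending only on $L$, the Gaussian normalisation gives
\begin{equation}\label{BFK}
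C^2={\rm v}_g(S)\,{\det}_{\rm Fr}\big(({\bf R}(0)+\Pi)(2\bD_0)^{-1}\big)\,\frac{\prod_j\det\Delta_{S_j}}{\det{}'\Delta_S}.
\end{equation}
Following \cite{BFK}, set ${\bf R}_0(\lambda)=2\sqrt{\bD^2+\lambda}$ and
\[
h(\lambda)=\log\det(\Delta_S+\lambda)-\sum_j\log\det(\Delta_{S_j}+\lambda)-\log{\det}_{\rm Fr}\big({\bf R}(\lambda){\bf R}_0(\lambda)^{-1}\big).
\]
By Krein's formula, the difference of the resolvents on $S$ and on $\sqcup S_j$ has trace $\operatorname{Tr}({\bf R}^{-1}{\bf R}')$. Hence $h'=\operatorname{Tr}({\bf R}_0^{-1}{\bf R}_0')$, which depends only on $L$.

As $\lambda\to\infty$, the Fredholm determinant tends to $1$, because the collars are flat. Up to $o(1)$, the other terms are determined by the differences of the heat coefficients. These are local on the collars, so they too depend only on $L$. Thus $h$ depends only on $L$.

As $\lambda\to0$, the lowest eigenvalue of ${\bf R}(\lambda)$ is asymptotic to $\lambda{\rm v}_g(S)/(2\pi L)$. So the right side of \eqref{BFK} equals $2\pi L\lim_{\lambda\to0}\lambda^{L/2}e^{-h(\lambda)}$. Therefore $C$ has the same value as on an orientable surface.
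\end{proof}

\subsection{The projective plane}\label{sub:rp2}

The Green function of $(\RP,\hat g)$ with zero mean is $G-1$, and $G+\log d_{\hat g}$ vanishes on the diagonal. So $X$ is the sum of $X_{\hat g}$ and an independent standard Gaussian, and $M=M_\gamma^{\hat g}(X,\cdot)$. Girsanov's theorem gives
\[
\Big\langle\prod_iV_{\alpha_i}(x_i)\Big\rangle_{\RP,\hat g}
=Z_\times\,e^{\sum_{i<j}\alpha_i\alpha_jG(x_i,x_j)}\int_\R e^{(\sum_i\alpha_i-Q)c}\,
\E\Big[e^{-\mu e^{\gamma c}\int e^{\gamma\sum_i\alpha_iG(x_i,x)}M(\dd x)}\Big]\dd c ,
\]
with $Z_\times=e^{-Q^2/2}({\rm v}_{\hat g}(\RP)/\det'\Delta_{\RP})^{1/2}$.

For a single insertion the integral diverges at $c=-\infty$. As for the disk \cite{ARS}, one subtracts the divergent terms of the Taylor series of the exponential. The result is $Z_\times U(\alpha)$, with $U$ as in \eqref{defU}.

We need the same moment in cylindrical coordinates. For $x\in\D$ write $s=-\log|x|$. For $t\geq0$, let $\xi_t$ be the average of $X$ over $|x|=e^{-t}$, and put
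\[
Y_t=\int_\D e^{-\gamma^2u(s-t)_+}M_\gamma^{g_{\mathbb A}}(X-\xi_t,\dd x)
=e^{-\gamma\xi_t}\int_\D e^{\gamma QG(0,x)-\gamma^2u(s-t)_+}M(\dd x).
\]
With $\ell=\log(1+e^{-2t})$, formula \eqref{G} gives
\[
\E[\xi_tX(x)]=G(0,x)-(s-t)_++\ell,\qquad \E[\xi_t^2]=t+2\ell .
\]
Girsanov's theorem, applied to the factor $e^{-\gamma u\xi_t}$, then yields
\begin{equation}\label{Yt}
\E[Y_t^u]=e^{\gamma^2u^2t/2}\,m(u).
\end{equation}

\subsection{The crosscap state}

We define $\mc C_t:=e^{-c_{\rm L}t/12}\mc A_{\M_t}$, without insertions. We write $\mc C_t^0$ for the same function with $\mu=0$; it does not depend on $c$.

\begin{lemma}\label{lem:C}
\begin{enumerate}
\item The measure $e^{Q^2t/2}\mc C_t^0\,\mathbb P_\T$ is the law of the trace of $X-\xi_t$ on $|x|=e^{-t}$.
\item One has $0\leq\mc C_t\leq\mc C_t^0$ and $\|\mc C_t^0\|_{2}\leq e^{\pi^2/(48t)}$.
\item There are $C,\epsilon>0$, depending on $t$, such that $\|\mc C_t(c,\cdot)-\mc C_t^0\|_2\leq Ce^{\epsilon c}$ and $\|\mc C_t(c,\cdot)\|_2\leq Ce^{-c}$.
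\item One has $e^{-\tau\bH}\mc C_t=\mc C_{t+\tau}$, and $\mc C_t\in e^{-\delta c_-}\mc D$ for every $\delta>0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Functions on $\M_t$ are functions on $[-t,t]\times\T$ invariant under $(s,\theta)\mapsto(-s,\theta+\pi)$. At $s=0$, their even Fourier modes satisfy the Neumann condition and their odd modes the Dirichlet condition. So $\bD_{\M_t}$ kills constants, and multiplies the modes $\pm n$ by $n\frac{1-(-q)^n}{1+(-q)^n}$.

The Dirichlet determinant of $[0,T]\times\T$ is $d(T)=\frac T\pi e^{-T/6}\prod_{n\geq1}(1-e^{-2nT})^2$, and it is invariant under scaling of the cylinder. The odd modes of $\M_t$ contribute $d(t)/d(2t)$ to the determinant, and the even modes $d(4t)/d(2t)$. Hence
\[
\det\Delta_{\M_t}=e^{-t/6}\prod_{n\geq1}(1+(-q)^n)^2 .
\]
Gaussian integration, mode by mode, now gives
\[
\E[\mc C_t^0]=e^{-Q^2t/2},\qquad \E[(\mc C_t^0)^2]=e^{-Q^2t}\prod_{n\geq1}(1-q^{2n})^{-1}\leq e^{\pi^2/(24t)} .
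\]
This proves (2). The measure in (1) is a probability measure. It is Gaussian with quadratic form $\bD+\bD_{\M_t}$, the sum of the Dirichlet-to-Neumann maps of a disk and of $\M_t$. This proves (1).

The explicit form of $\mc C_t^0$ shows that it lies in $L^r(\mathbb P_\T)$ for some $r>2$. Under the law in (1), the chaos mass of $\M_t$ has a finite mean and finite negative moments. So (3) follows from H\"older's inequality.

Finally, $e^{-\tau\bH}$ is proportional to the amplitude of a flat cylinder \cite{GKRV2}. Proposition \ref{glue} therefore gives the identity in (4) up to a constant independent of $\mu$. Taking $\mu=0$ and comparing means shows that the constant is $1$. The last claim follows from (3) and Proposition \ref{known}(1).
\end{proof}

\section{Scattering coefficients of the crosscap state}\label{sec:scat}

Since $\mc C_t$ does not decay as $c\to-\infty$, its pairing with an eigenstate must be regularised. For $\re\lambda>|\re\alpha-Q|$, put
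\[
\widehat{\mc C}_t(\alpha,\lambda;\nu,\tilde\nu):=\mc C_t(e^{\lambda c_-}\Psi_{\alpha,\nu,\tilde\nu}),\qquad
\mc L(\alpha,\lambda):=\int_{-\infty}^0e^{\lambda c}\Psi_{\alpha,\nu,\tilde\nu}(c,\cdot)\,\dd c\ \in L^2(\mathbb P_\T).
\]

\begin{lemma}\label{lem:poles}
For fixed $t,\nu,\tilde\nu$, both functions have the form
\[
\frac{\alpha-Q}{\lambda^2-(\alpha-Q)^2}\,h(\alpha,\lambda),
\]
where $h$ extends holomorphically to a neighbourhood of $(Q+i\R)\times\{0\}$.
\end{lemma}

\begin{proof}
Write $\Psi=\Psi_{\alpha,\nu,\tilde\nu}$, $n=|\nu|+|\tilde\nu|$ and $E=2\Delta_\alpha+n$. Consider
\[
f_\alpha=(e^{-\bH^0}-e^{-E})({\bf 1}_{c<0}\Psi).
\]
For $c>0$ it has Gaussian decay. For $c<0$ it equals $(e^{-\bH^0}-e^{-\bH})\Psi-e^{-\bH^0}({\bf 1}_{c>0}\Psi)$. By Lemma \ref{lem:FK}, there is $\epsilon>0$ such that $f_\alpha$ is holomorphic in $|\re\alpha-Q|<\epsilon$ with values in $e^{-\epsilon|c|}\mc H$. Its Laplace transform in $c$ is
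\[
\big(e^{\lambda^2/2-Q^2/2-{\bf P}}-e^{-E}\big)\mc L(\alpha,\lambda),
\]
and this is therefore holomorphic near every point $(Q+ip_0,0)$ with $p_0$ real.

The operator in brackets is invertible near that point, unless $j=n+p_0^2/2$ is an integer. In that case it is invertible on the orthogonal complement of $\ker({\bf P}-j)$. The component of $\mc L$ in this kernel is $h_0/(\lambda^2-(\alpha-Q)^2-p_0^2)$, with $h_0$ holomorphic.

If $p_0\neq0$, the denominator vanishes simply on a smooth complex curve through the point. This curve contains the arc $\alpha=Q+ip$, $|p|<|p_0|$, $\lambda=(p_0^2-p^2)^{1/2}>0$. On this arc the integral defining $\mc L$ converges. So $h_0$ vanishes on the arc, hence on the curve, and $\mc L$ is holomorphic at the point.

If $p_0=0$, we use $\Psi_{Q,\nu,\tilde\nu}=0$, which provides the factor $\alpha-Q$. This proves the claim for $\mc L$.

By Lemma \ref{lem:C}(3), the difference $\widehat{\mc C}_t-\E[\mc C_t^0\mc L]$ is holomorphic near $(Q+i\R)\times\{0\}$. It vanishes at $\alpha=Q$, and the claim for $\widehat{\mc C}_t$ follows.
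\end{proof}

We now identify the coefficient of the primary state with $U$. We use a semigroup version of the Poisson operator of \cite[Section 6]{GKRV1} and \cite[Appendix B]{GRW}, which gives bounds uniform in $\im\alpha$.

\begin{proposition}\label{prop:strip}
Write $\alpha=Q-\gamma u$. There is $\theta_0>\frac12$ such that $U$ extends meromorphically to a neighbourhood of $\{0\leq\re u<\theta_0\}$. Its only possible pole there is a simple pole at $u=0$. On the line $\re u=0$,
\begin{equation}\label{Uline}
\widehat{\mc C}_t(\alpha,0;\emptyset,\emptyset)=e^{-2t\Delta_\alpha}U(\alpha),\qquad U(\alpha)=R(\alpha)U(2Q-\alpha).
\end{equation}
For $0<\re u\leq\frac12$ and $|\im u|\geq1$,
\begin{equation}\label{growth}
|U(\alpha)|\leq C(\re u)^{-2}e^{3|\im u|}.
\end{equation}
\end{proposition}

\begin{proof}
Fix $\frac12<\theta_0<\theta<\min(1,2/\gamma^2)$, and put $\Theta_\alpha={\bf 1}_{c<0}e^{-\gamma uc}$.

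\medskip\noindent\textbf{Step 1: Resolvent formula for $\Psi_\alpha$.}
For $\tau\in(0,1]$, let $\zeta=e^{-2\tau\Delta_\alpha}$ and $f_\alpha=(e^{-\tau\bH}-\zeta)\Theta_\alpha$. We claim that
\begin{equation}\label{falpha}
\|(1+|c|)f_\alpha\|_{\mc H}\leq C\qquad\text{uniformly in }\tau\in(0,1],\quad 0<\re u<\theta_0 .
\end{equation}
Since $e^{-\tau\bH^0}e^{-\gamma uc}=\zeta e^{-\gamma uc}$, the function $(e^{-\tau\bH^0}-\zeta)\Theta_\alpha$ has uniform Gaussian decay in $|c|$. By \eqref{FK}, the same holds for $(e^{-\tau\bH}-e^{-\tau\bH^0})\Theta_\alpha$ when $c>0$. When $c<0$, the inequality $1-e^{-x}\leq x^\theta$ bounds the $L^2(\mathbb P_\T)$ norm of the latter function by
\[
Ce^{\gamma(\theta-\re u)c}\,\E\big[e^{-2\gamma(\re u)B_\tau}M_\tau^{2\theta}\big]^{1/2}.
\]
The expectation is bounded because $2\theta<4/\gamma^2$. This proves \eqref{falpha}.

For small real $u>0$ we have $\Psi_\alpha-\Theta_\alpha\in\mc H$. Indeed, let $Z$ be the chaos integral in \eqref{Psi}. For $c<0$,
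\[
|\Psi_\alpha-\Theta_\alpha|\leq Ce^{\gamma uc/2}\,\E_\varphi[Z^{3u/2}].
\]
The part of $Z$ coming from $|x|>\frac12$ is integrable. By \eqref{mom}, the rest contributes at most $C\exp(\frac32\gamma u\sup_{|x|\leq1/2}P\varphi)$. So $\E_\varphi[Z^{3u/2}]$ is square integrable when $3u\le1$.

Since $(e^{-\tau\bH}-\zeta)(\Psi_\alpha-\Theta_\alpha)=-f_\alpha$, we get for these $u$
\begin{equation}\label{poisson}
\Psi_\alpha-\Theta_\alpha=-(e^{-\tau\bH}-\zeta)^{-1}f_\alpha .
\end{equation}
Now $\zeta=e^{-\tau Q^2/2}e^{\tau\gamma^2u^2/2}$. It stays outside the spectrum $[0,e^{-\tau Q^2/2}]$ of $e^{-\tau\bH}$ when $0<\re u<\theta_0$ and $\tau\gamma^2|u|^2<1$. By analytic continuation, \eqref{poisson} holds in that whole region.

Let $d\leq1$ be a lower bound for the distance from $\zeta$ to the spectrum. Commute $c$ through the resolvent, and use Lemma \ref{lem:FK} and \eqref{falpha}. This gives $\|(1+|c|)(\Psi_\alpha-\Theta_\alpha)\|_{\mc H}\leq Cd^{-2}$. In particular this norm is locally bounded in the strip. For $|\im u|\geq1$, choose $\tau=(1+\gamma^2|u|^2)^{-1}$. Then $|\im\zeta|\geq C^{-1}\re u/|\im u|$, so
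\begin{equation}\label{Psibound}
\|(1+|c|)(\Psi_\alpha-\Theta_\alpha)\|_{\mc H}\leq C|\im u|^2(\re u)^{-2}.
\end{equation}

\medskip\noindent\textbf{Step 2: Continuation of $U$.}
We claim that, for real $u\in(0,\theta_0)$,
\begin{equation}\label{Upair}
e^{-2t\Delta_\alpha}U(\alpha)=\mc C_t(\Psi_\alpha-\Theta_\alpha)+(\mc C_t-\mc C_t^0)(\Theta_\alpha)-\frac{e^{-Q^2t/2}}{\gamma u}.
\end{equation}
By Lemma \ref{lem:C}(1), \eqref{Psi} and the Markov property,
\[
\E[\mc C_t(c,\varphi)\Psi_\alpha(c,\varphi)]=e^{-Q^2t/2}e^{-\gamma uc}\,\E[e^{-\mu e^{\gamma c}Y_t}].
\]
So the right side of \eqref{Upair} equals
\[
e^{-Q^2t/2}\int_\R e^{-\gamma uc}\,\E[e^{-\mu e^{\gamma c}Y_t}-1]\,\dd c=e^{-Q^2t/2}\gamma^{-1}\mu^u\Gamma(-u)\E[Y_t^u],
\]
and \eqref{Yt} proves the claim.

By Step 1, the first term in \eqref{Upair} is holomorphic in $0<\re u<\theta_0$. Lemma \ref{lem:C}(1) also gives $\E|\mc C_t(c,\varphi)-\mc C_t^0(\varphi)|\leq Ce^{\gamma c}$, with $C$ uniform for $t\leq1$. So the second term is holomorphic and bounded in that strip. This continues $U$ to the open strip.

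Insert the factor $e^{\lambda c_-}$ in the two pairings in \eqref{Upair}, and replace the last term by $e^{-Q^2t/2}/(\lambda-\gamma u)$. The result is meromorphic in $\re\lambda>0$, and equals $\widehat{\mc C}_t(\alpha,\lambda;\emptyset,\emptyset)$ for $\re\lambda>\gamma\re u$. Letting $\lambda\downarrow0$, we see that $e^{-2t\Delta_\alpha}U(\alpha)=\widehat{\mc C}_t(\alpha,0;\emptyset,\emptyset)$ near the line $\re u=0$. Lemma \ref{lem:poles} then continues $U$ across this line. The reflection relation follows from Proposition \ref{known}(4).

\medskip\noindent\textbf{Step 3: Growth.}
For $t\le1$, combine \eqref{Upair}, \eqref{Psibound} and Lemma \ref{lem:C}(2):
\[
|U(\alpha)|\leq C\frac{|\im u|^2}{(\re u)^2}\exp\Big(\frac{\gamma^2t}2|\im u|^2+\frac{\pi^2}{48t}\Big).
\]
Take $t=1/|\im u|$. Since $\gamma^2/2+\pi^2/48<3$, we obtain \eqref{growth}.
\end{proof}

\section{The crosscap structure constant}\label{sec:U}

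\subsection{Analyticity near the real axis}

The following argument is adapted from \cite{KRV2}.

\begin{lemma}\label{lem:an}
The function $m$ is real analytic on $(0,4/\gamma^2)$.
\end{lemma}

\begin{proof}
The process $B_s=\xi_s-\xi_0$ is a Brownian motion, and $Y_0=\int e^{\gamma(B_s-\gamma us)}M'(\dd x)$. Here $M'$ is independent of $B$. The masses $M'(T\leq s<T+1)$ have moments of every order less than $4/\gamma^2$, bounded in $T$.

Let $Y(v,T)=\int_{s<T}e^{\gamma(B_s-\gamma vs)}\dd M'$ and
\[
m_T(u)=\E\big[e^{-\gamma uB_T-\gamma^2u^2T/2}\,Y(0,T)^u\big].
\]
This is holomorphic for $0<\re u<4/\gamma^2$. For real $u$ it equals $\E[Y(u,T)^u]$, which increases to $m(u)$ by \eqref{Yt}.

Let $v=\re u$. We use the martingale property of the exponential, the bound $|x^u-y^u|\leq\frac{|u|}v|x^v-y^v|$, and Girsanov's theorem. They give
\[
|m_{T+1}(u)-m_T(u)|\leq\frac{|u|}v\,e^{\gamma^2(\im u)^2(T+1)/2}\,\E\big[Y(v,T+1)^v-Y(v,T)^v\big].
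\]
Now $\E[(Y(v,T+1)-Y(v,T))^v]\leq Ce^{-\gamma^2v^2T/2}$. So the expectation on the right decays exponentially, locally uniformly in $v$: use subadditivity if $v\leq1$, and H\"older's inequality if $v>1$. Hence $m_T$ converges uniformly near each real point.
\end{proof}

\subsection{The BPZ equation on the projective plane}

In this subsection and the next we fix $1<u<\min(2,2/\gamma)$, and set
\[
a=1-2b^2(u-1),\qquad \kappa=b^2(2u-1).
\]
Then $u<4/\gamma^2$ and $0<\kappa<b^2u^2<1$. We lift $M$ to a measure on $\hat\C$ invariant under $x\mapsto x^*$, and define
\[
N_z(\dd x)=\Big(\frac{|x-z||1+z\bar x|}{1+|x|^2}\Big)^{2b^2}e^{2aG(0,x)}M(\dd x),\qquad
Z_z=\tfrac12N_z(\hat\C),\qquad \Phi=\E[Z_z^u].
\]
The measure $N_z$ is invariant under $x\mapsto x^*$. Its mean has Lebesgue density
\[
\varrho_z(x)=|x-z|^{2b^2}|1+z\bar x|^{2b^2}|x|^{-2a}(1+|x|^2)^{-4b^2(u-1)-2b^2}.
\]
Up to explicit factors, $\Phi$ is the two-point function with weight $Q+\gamma/2-\gamma u$ at $0$ and weight $-\gamma/2$ at $z$. It depends only on $\eta=|z|^2$. Since $Z_{z^*}=\eta^{-2b^2}Z_z$,
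\begin{equation}\label{sym}
\Phi(0)=m(u),\qquad \Phi(\eta)=\eta^{2b^2u}\,\Phi(1/\eta).
\end{equation}

The corresponding equation on the sphere was proved in \cite{KRV1}. Here we integrate by parts on the double.

\begin{proposition}\label{prop:bpz}
For $\eta>0$,
\begin{equation}\label{ode}
\eta(1+\eta)\Phi''+\big(a-b^2+(a-3b^2)\eta\big)\Phi'+2ub^4\Phi=0 .
\end{equation}
\end{proposition}

\begin{proof}
Fix $z\neq0$. For functions $f(x)$ and $k(x,y)$ write
\[
\one f=\E\Big[Z_z^{u-1}\!\int f\,\dd N_z\Big],\qquad
\two k=(u-1)\,\E\Big[Z_z^{u-2}\!\iint k\,\dd N_z\,\dd N_z\Big].
\]

\medskip\noindent\textbf{Step 1: Domination.}
Let $h(x)=1+|x-z|^{-1}+|x-z^*|^{-1}$ and $\bar Z=\int e^{2aG(0,x)}M(\dd x)$, so that $Z_z\leq C\bar Z$. We claim that
\begin{equation}\label{dom}
\E\Big[\bar Z^{u-1}\int h^2\,\dd N_z\Big]<\infty,\quad\text{locally uniformly in }z\ne0 .
\end{equation}
Away from $z$ and $z^*$, it suffices that $\E[\bar Z^u]<\infty$. This holds by \eqref{mom}, because $u<2u-1$ and $u<4/\gamma^2$.

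Near $z$, Girsanov's theorem gives the integral of $|x-z|^{2b^2-2}$ against a moment of order $u-1$ with an extra weight $\gamma$ at $x$. That moment is bounded, since $u-1<4/\gamma^2-1=2(Q-\gamma)/\gamma$. The point $z^*$ is treated in the same way. This proves \eqref{dom}. By Cauchy--Schwarz, $\two{h(x)h(y)}\leq2(u-1)\one{h^2}<\infty$.

\medskip\noindent\textbf{Step 2: Derivatives of $\Phi$.}
We have $\partial_z\log\varrho_z(x)=b^2(\frac1{z-x}+\frac1{z-x^*})$. Using the symmetry of $N_z$, we obtain, in the sense of distributions,
\begin{align}
\partial_z\Phi&=ub^2\one{\frac1{z-x}},\label{d1}\\
\partial_z^2\Phi&=ub^2\Big[\one{\frac{b^2-1}{(z-x)^2}+\frac{b^2}{(z-x)(z-x^*)}}+b^2\two{\frac1{(z-x)(z-y)}}\Big].\label{d2}
\end{align}
To justify this, add $\delta^2(1+|x|^2)$ to $|x-z|^2$ and to $|1+z\bar x|^2$ in the definition of $N_z$, differentiate, and let $\delta\to0$. Since $b^2<1$, Cauchy--Schwarz bounds every term by a multiple of the random variable in \eqref{dom}.

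\medskip\noindent\textbf{Step 3: Integration by parts.}
Let $v$ be smooth, complex-valued and compactly supported in $\C\setminus\{0,z,z^*\}$. We claim that
\begin{equation}\label{loop}
\one{\partial v+v\Big(\frac{b^2}{x-z}+\frac{b^2}{x-z^*}-\frac ax-\frac{2b^2}{x-x^*}\Big)}=b^2\two{\frac{v(x)-v(y)}{x-y}} .
\end{equation}
View $x,y$ as unit vectors of $\R^3$, and let $k_r(x,y)=-\frac12\log\frac{1-r\,x\cdot y}2$ for $0<r<1$. The kernels
\[
k_r(x,y)+k_r(x,y^*)=\log2+\sum_{j\geq1}\frac{r^{2j}(x\cdot y)^{2j}}{2j}
\]
are smooth and increase to $G$, with positive definite increments. The associated chaos measures form a martingale. As $r\uparrow1$, the regularised $N_z$ converges weakly almost surely, and its mass converges in $L^u$.

For the regularised field, the integral over $\C$ of $\partial_x\big(v\varrho_z\,\E[e^{\gamma X(x)-\frac{\gamma^2}2\E X(x)^2}Z_z^{u-1}]\big)$ vanishes. By Girsanov's theorem and the symmetry of $N_z$, this reads
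\[
\one{\partial v+v\,\partial_x\log\varrho_z}+2b^2\two{v(x)\partial_xk_r+v(y)\partial_yk_r}=0 .
\]
A smooth vector field acting on both variables maps $1-x\cdot y$ to $O(1-x\cdot y)$. So the last kernel is bounded uniformly in $r$. Off the diagonal it converges locally uniformly to
\[
-\frac12\,\frac{v(x)-v(y)}{x-y}+\frac12\,\frac{v(x)}{x-x^*}+\frac12\,\frac{v(y)}{y-y^*},
\]
where we used $\bar x/(1+|x|^2)=1/(x-x^*)$. Since $N_z$ has no atoms, we may pass to the limit. Using $\two{f(x)}=2(u-1)\one f$ and the formula for $\varrho_z$, we obtain \eqref{loop}.

\medskip\noindent\textbf{Step 4: Choice of the vector field.}
Take $v(x)=x/(z-x)$, multiplied by cutoffs which vanish in shrinking disks around $0,\infty,z,z^*$. The two integrands in \eqref{loop} are bounded by $Ch(x)^2$ and $Ch(x)h(y)$, uniformly in the cutoffs. By Step 1, \eqref{loop} holds for $v(x)=x/(z-x)$ itself. For this function,
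\[
\frac{v(x)-v(y)}{x-y}=\frac z{(z-x)(z-y)},\qquad
\one{\frac{2v(x)}{x-x^*}}=\one{\frac z{(z-x)(z-x^*)}} .
\]
Put $J=\one{1/(z-x)}$ and $J^*=\one{1/(z^*-x)}$. Comparing \eqref{loop} with \eqref{d2} gives
\[
-\frac{z\,\partial_z^2\Phi}{ub^2}+(b^2-a)J+b^2\,\frac{zJ-z^*J^*}{z-z^*}=0 .
\]
By \eqref{d1}, $zJ=\eta\Phi'/(ub^2)$, which is real. The substitution $x\mapsto x^*$ gives $z^*J^*=2\Phi-\overline{zJ}$. Finally, $z^2\partial_z^2\Phi=\eta^2\Phi''$ and $z/(z-z^*)=\eta/(1+\eta)$. Substituting, we get \eqref{ode} in the sense of distributions, and hence classically.
\end{proof}

\subsection{Operator product expansion and shift equation}

\begin{lemma}\label{lem:ope}
As $\eta\to0$, one has $\Phi(\eta)=m(u)+D\eta^\kappa+o(\eta^\kappa)$, where
\[
D=\pi u\,l\big(2b^2(u-1)\big)\,l(1+b^2)\,l(-\kappa)\,m(u-1).
\]
\end{lemma}

\begin{proof}
We work in the fundamental domain, so that $Z_z=N_z(\D)$. Write $Z_z-Z_0=\delta_1+\delta_2$, where $\delta_1$ comes from $|x|\leq2|z|$ and $\delta_2$ from the rest of $\D$. For $1<u\leq2$ and $Z+\delta\geq0$,
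\[
|(Z+\delta)^u-Z^u-uZ^{u-1}\delta|\leq C\min(|\delta|^u,Z^{u-2}\delta^2).
\]
Therefore
\[
\big|\Phi(\eta)-m(u)-u\,\E[Z_0^{u-1}(Z_z-Z_0)]\big|\leq C\,\E|\delta_1|^u+C\,\E[Z_0^{u-2}\delta_2^2].
\]
By \eqref{scal}, $\E|\delta_1|^u\leq C|z|^{2b^2u^2}$. A dyadic annulus $A_r$ of radius $r\geq2|z|$ contributes at most $C|z|r^{-1}N_0(A_r)$ to $|\delta_2|$, and
\[
\E[Z_0^{u-2}N_0(A_r)^2]\leq\E[N_0(A_r)^u]\leq Cr^{2b^2u^2}.
\]
Since $b^2u^2<1$, Minkowski's inequality gives $\E[Z_0^{u-2}\delta_2^2]\leq C|z|^{2b^2u^2}$. Both errors are $o(\eta^\kappa)$, because $b^2u^2-\kappa=b^2(u-1)^2>0$.

By Girsanov's theorem, the linear term is $u\int_\D(\varrho_z-\varrho_0)(x)\,w(x)\,\dd^2x$, where
\[
w(x)=\E\Big[\Big(\int_\D e^{\gamma^2G(x,y)}N_0(\dd y)\Big)^{u-1}\Big].
\]
This function is radial, and it is bounded away from $x=0$ by \eqref{mom}. It tends to $m(u-1)$ as $x\to0$. Indeed, by \eqref{scal} the region $|y|\leq2|x|$ contributes $O(|x|^{2b^2(u-1)^2})$, and dominated convergence applies outside this region.

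Integrate first over the argument of $x$. For $|x|\geq2|z|$ this removes the term linear in $z$, and leaves $O(|z|^2|x|^{-2}\varrho_0(x))$. Put $x=zy$. Since $a<1$ and $\kappa<1$, dominated convergence shows that the linear term is asymptotic to
\[
\eta^\kappa\,u\,m(u-1)\int_\C\big(|1-y|^{2b^2}-|y|^{2b^2}\big)|y|^{-2a}\,\dd^2y,
\]
the angular integration being done first. This integral is the analytic continuation of the complex beta integral
\[
\int_\C|y|^{2A-2}|1-y|^{2B-2}\dd^2y=\pi\,l(A)\,l(B)\,l(1-A-B)
\]
to $A=1-a$, $B=1+b^2$. This gives the stated value of $D$.
\end{proof}

Put
\[
\Lambda(u)=\Gamma(1-2b^2u)\cos(\pi b^2u)=\sqrt\pi\,4^{-b^2u}\,\frac{\Gamma(1-b^2u)}{\Gamma(\frac12+b^2u)}.
\]

\begin{proposition}\label{prop:shift}
For $1<u<\min(2,2/\gamma)$,
\begin{equation}\label{shift}
\frac{m(u)}{m(u-1)}=\frac{\pi\,l(b^2)}{4(u-\frac12)}\,\frac{\Lambda(u)}{\Lambda(u-1)} .
\end{equation}
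\end{proposition}

\begin{proof}
Equation \eqref{ode} is hypergeometric in the variable $-\eta$, with parameters $(-b^2,-2b^2u;1-\kappa)$. By Lemma \ref{lem:ope},
\[
\Phi(\eta)=m(u)\,{}_2F_1(-b^2,-2b^2u;1-\kappa;-\eta)+D\eta^\kappa\,{}_2F_1(\kappa-b^2,-b^2;1+\kappa;-\eta).
\]
By \eqref{sym}, $\Phi(\eta)\sim m(u)\eta^{2b^2u}$ as $\eta\to\infty$. The connection formula at infinity therefore gives
\[
m(u)=-\frac{\sin\pi b^2}{\sin\pi\kappa}\,m(u)+\frac{\Gamma(1+\kappa)\Gamma(\kappa)}{\Gamma(2b^2(u-1))\,\Gamma(1+2b^2u)}\,D .
\]
Now $\sin\pi\kappa+\sin\pi b^2=2\sin(\pi b^2u)\cos(\pi b^2(u-1))$ and $l(1+b^2)=-b^4l(b^2)$. Inserting the value of $D$, we find
\[
2\sin(\pi b^2u)\,\Lambda(u-1)\,m(u)=\frac{\pi^2ub^4\,l(b^2)}{\kappa\,\Gamma(1+2b^2u)}\,m(u-1).
\]
Euler's reflection formula gives $1/\Gamma(1+2b^2u)=\Lambda(u)\sin(\pi b^2u)/(\pi b^2u)$, and \eqref{shift} follows.
\end{proof}

\subsection{Proof of Theorem \ref{th:U}}

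Let $U_*$ and $m_*$ be the right sides of \eqref{hikida} and \eqref{moments}. The duplication formula shows that $U_*(Q-\gamma u)=\gamma^{-1}\mu^u\Gamma(-u)m_*(u)$. The function $m_*$ satisfies \eqref{shift}, and $U_*(\alpha)=R(\alpha)U_*(2Q-\alpha)$. In $-\frac12<\re u<1$, the function $U_*$ has no zeros, and it has a simple pole at $u=0$. By Stirling's formula, $1/U_*$ is polynomially bounded in $0\leq\re u\leq\frac12$.

Let $f(u)=(U/U_*)(Q-\gamma u)$. By Proposition \ref{prop:strip}, $f$ is holomorphic near $\{0\leq\re u<\theta_0\}$, and $f(-u)=f(u)$ near the imaginary axis. By Lemma \ref{lem:an} and Proposition \ref{prop:shift}, $f$ extends along the real axis to an analytic function of period $1$. Hence $f(1-u)=f(u)$, first for real $u$ and then in the strip $1-\theta_0<\re u<\theta_0$. The two symmetries extend $f$ to an entire function of period $1$.

By \eqref{growth} and these symmetries,
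\[
|f(u)|\leq C\operatorname{dist}(\re u,\mathbb Z)^{-2}e^{4|\im u|}.
\]
Averaging the subharmonic function $|f|^{1/4}$ over unit disks removes the singular factor, so $|f(u)|\leq Ce^{4|\im u|}$. Since $4<2\pi$, shifting the contour shows that all non-constant Fourier coefficients of $f$ vanish. Thus $f$ is constant. Finally,
\[
m(1)=\pi\int_0^1\frac{r^{b^2-1}}{(1+r)^{2b^2}}\,\dd r=\frac\pi2\,\frac{\Gamma(b^2)^2}{\Gamma(2b^2)}=m_*(1),
\]
so $f=1$. \qed

\medskip
On the spectrum line, \eqref{hikida} gives
\begin{equation}\label{absU}
|U(Q+ip)|^2=\pi^2\coth\frac{\pi p}\gamma\,\coth\frac{\pi\gamma p}4 .
\end{equation}

\section{Ward identities and the doubling trick}\label{sec:ward}

\subsection{Variation formula for the M\"obius strip}

For a vector field $v=\sum_nv_nw^{n+1}\partial_w$ holomorphic near $\T$, put $\bH_v=-\sum_n(v_n\bL_n+\bar v_n\tL_n)$. We use \cite[Theorem 4.32]{BGKR}, in the following form. Let $f_\sigma$ be the flow of $v$ and let $r<1$. Let $\mc A_\sigma$ be the amplitude of the annulus with boundary parametrisations ${\rm Id}|_\T$ and $rf_\sigma|_\T$, for a smooth family of admissible metrics starting at $g_{\mathbb A}$. Then $\mc A_\sigma$, acting on $\mc D$ through the inner boundary, is differentiable at $\sigma=0$. Its derivative is $-\mc A_0\bH_v$ plus a scalar multiple of $\mc A_0$.

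\begin{proposition}\label{prop:ward}
For $n\geq1$, $\delta>0$ and $F\in e^{\delta c_-}\mc D$,
\begin{equation}\label{ward}
\mc C_t(\tL_{-n}F)=(-q)^n\mc C_t(\bL_nF),\qquad \mc C_t(\bL_{-n}F)=(-q)^n\mc C_t(\tL_nF).
\end{equation}
\end{proposition}

\begin{proof}
For $\beta\in\C\setminus\{0\}$, consider the vector field
\[
\big(\beta x^{n+1}-(-1)^n\bar\beta x^{1-n}\big)\partial_x .
\]
It commutes with $x\mapsto x^*$, and it vanishes at some $x_0\in\T$. Let $v$ be its expression in the boundary coordinate $w=e^tx$. Then
\begin{equation}\label{Hv}
-\bH_v=\beta\big(e^{-tn}\bL_n-(-1)^ne^{tn}\tL_{-n}\big)+\bar\beta\big(e^{-tn}\tL_n-(-1)^ne^{tn}\bL_{-n}\big).
\end{equation}

Let $\mc C_t^{(\epsilon)}$ be the crosscap state with an insertion of small weight $\epsilon>0$ at $x_0$. The Dirichlet Green function is positive, so Girsanov's theorem gives $\mc C_t^{(\epsilon)}\leq Ce^{\epsilon(c+P\varphi(x_0))}\mc C_t$. As in Lemma \ref{lem:C}(3), it follows that $\mc C_t^{(\epsilon)}\in\mc H$. By dominated convergence, $\mc C_t^{(\epsilon)}\to\mc C_t$ in $e^{-\delta c_-}\mc H$ as $\epsilon\to0$. Since $\mc C_t^{(\epsilon)}=e^{-t\bH/2}\mc C_{t/2}^{(\epsilon)}$, the convergence also holds in $e^{-\delta c_-}\mc D$.

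For small $\sigma$, the flow maps $\M_t$ conformally onto a M\"obius strip with deformed boundary, and it fixes $x_0$. The deformed strip is the gluing of $\M_{t/2}$ with the annulus of amplitude $\mc A_\sigma$, where $r=e^{-t/2}$. By both parts of Proposition \ref{glue}, the functional $\mc C_{t/2}^{(\epsilon)}\circ\mc A_\sigma$ is a scalar multiple of $\mc C_t^{(\epsilon)}$ for every small $\sigma$.

Differentiating at $\sigma=0$, we see that $\mc C_t^{(\epsilon)}\circ\bH_v$ is a multiple of $\mc C_t^{(\epsilon)}$. Letting $\epsilon\to0$ gives $\mc C_t\circ\bH_v=k\,\mc C_t$ on $e^{\delta c_-}\mc D$, for some scalar $k$. The rotation by $\pi/n$ preserves $\mc C_t$ and changes the sign of $\bH_v$. Hence $k=0$. Taking $\beta=1$ and $\beta=i$ in \eqref{Hv} gives \eqref{ward}.
\end{proof}

\begin{proposition}\label{prop:coef}
For $\alpha=Q+ip$ with $p\in\R\setminus\{0\}$,
\[
\widehat{\mc C}_t(\alpha,0;\nu,\tilde\nu)={\bf 1}_{|\nu|=|\tilde\nu|}\,(-q)^{|\nu|}F_\alpha(\nu,\tilde\nu)\,e^{-2t\Delta_\alpha}U(\alpha).
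\]
\end{proposition}

\begin{proof}
Let $\Psi$ be a descendant of $\Psi_\alpha$, and apply \eqref{ward} to $F=e^{\lambda c_-}\Psi$ with $\lambda>0$. By Proposition \ref{known}(2), moving $e^{\lambda c_-}$ past the generators produces terms
\[
i\lambda\,\mc C_t({\bf 1}_{c<0}e^{\lambda c}{\bf A}\Psi),
\]
where ${\bf A}$ is a creation or annihilation operator. These terms tend to $0$ with $\lambda$. Indeed, ${\bf A}\Psi\in e^{-\delta c_-}\mc H$ for all $\delta>0$, so the pairing with $\mc C_t-\mc C_t^0$ stays bounded by Lemma \ref{lem:C}(3). The pairing with $\mc C_t^0$ equals $\E[({\bf A}^{\top}\mc C_t^0)\mc L(\alpha,\lambda)]$, where ${\bf A}^\top\mc C_t^0\in L^2(\mathbb P_\T)$. It stays bounded by Lemma \ref{lem:poles}.

The functional $\Psi\mapsto\lim_{\lambda\downarrow0}\mc C_t(e^{\lambda c_-}\Psi)$ therefore satisfies \eqref{ward} on the span of the descendants. If $|\tilde\nu|\geq|\nu|$, use the first relation to replace the factors of $\tL_{-\tilde\nu}$, one at a time, by positive modes of $\bL$. Acting on $\bL_{-\nu}\Psi_\alpha$, these modes give $F_\alpha(\nu,\tilde\nu)\Psi_\alpha$ if the sizes agree, and $0$ otherwise. If $|\nu|>|\tilde\nu|$, use the second relation. We conclude with \eqref{Uline}.
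\end{proof}

\subsection{Convergence of the Ishibashi series}

The pole of $U$ at $p=0$ is compensated by the zero of $I_n$. The next lemma makes this quantitative in $n$. We write $\|F\|_\delta=\|e^{\delta c_-}F\|_{\mc H}$.

\begin{lemma}\label{lem:conv}
For all $t,\delta>0$,
\[
\sum_{n\geq0}\int_0^\infty|U(Q+ip)|\,e^{-tp^2/2-2tn}\,\|I_n(p)\|_\delta\,\dd p<\infty .
\]
\end{lemma}

\begin{proof}
Let $H_{p,\nu,\tilde\nu}$ be obtained from $\Psi_{Q+ip,\nu,\tilde\nu}$ by applying $F_{Q+ip}^{-1/2}$ to both indices. Then $I_n(p)=\sum_{|\nu|=n}H_{p,\nu,\nu}$. Compute the Hilbert--Schmidt norm of $e^{-s\bH}e^{\delta c_-}$ with \eqref{planch}. For every $s>0$ we get
\[
\sum_{\nu,\tilde\nu}\int_0^\infty e^{-s(p^2+2|\nu|+2|\tilde\nu|)}\|H_{p,\nu,\tilde\nu}\|_\delta^2\,\dd p<\infty .
\]
Since $d_n=e^{O(\sqrt n)}$, this implies
\begin{equation}\label{L2}
\int_0^\infty e^{-sp^2}\|I_n(p)\|_\delta^2\,\dd p\leq C_se^{5sn}.
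\end{equation}
Fix $r=\frac14\min(\delta,1)$. By \eqref{absU}, \eqref{L2} and Cauchy--Schwarz, the range $p\geq r$ gives a finite contribution.

For $p<r$, we first bound $m_n:=2+\sup\|I_n(p)\|_\delta$, the supremum being taken over complex $p$ with $|p|\leq2r$. The operator $\bL_{-k}$ is a combination of words in $\bL_{-1},\bL_{-2}$ whose coefficients have total modulus at most $2^k$. Applied to $\Psi_\alpha$, each such word gives an eigenstate of $\bH$. Applying Proposition \ref{known}(1) after each letter shows that $\|\Psi_{Q+ip,\nu,\tilde\nu}\|_\delta\leq e^{Cn^2}$ for $|\nu|=|\tilde\nu|=n\geq1$.

By the commutation relations, the entries of $F_{Q+ip}$ at level $n$ are also at most $e^{Cn^2}$. By Kac's formula \cite{KR}, the determinant of this matrix is a positive integer times
\[
\prod_{jk\leq n}\Big(\frac{p^2+(jb+k/b)^2}4\Big)^{d_{n-jk}},
\]
and each bracket has modulus at least $\frac12$. Cramer's rule now gives $\log m_n\leq Cn^2d_n=e^{O(\sqrt n)}$.

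Let $\Pi_n$ be the Taylor polynomial of $I_n$ at $0$ of degree $k_n=\lceil\log_2m_n\rceil$. Cauchy's estimates give $\|I_n(p)-\Pi_n(p)\|_\delta\leq p/r$ on $[0,r]$. Moreover $\Pi_n(0)=I_n(0)=0$. For polynomials of degree at most $k$, the inequalities of Markov and Nikolskii give $\sup_{[0,r]}|\Pi'|\leq C_rk^3\|\Pi\|_{L^2(0,r)}$. They extend to vector-valued polynomials by duality. Together with \eqref{L2}, this yields
\[
\sup_{0<p<r}\frac{\|I_n(p)\|_\delta}p\leq C_sk_n^3e^{5sn/2}\leq C'_se^{3sn}.
\]
Since $p|U(Q+ip)|$ is bounded on $(0,r)$, it suffices to take $s<t/2$.
\end{proof}

\subsection{Proof of Theorem \ref{th:state}}

Let $A\in e^{\delta c_-}\mc H$. Choose $\psi\in C_c^\infty(0,2)$ equal to $1$ near $1$, and put $A_\tau=\psi(e^{-\tau\bH})A$. By Fourier inversion and Lemma \ref{lem:FK},
\[
\|[c_-,\psi(e^{-\tau\bH})]\|\leq C\|[c_-,e^{-\tau\bH}]\|\leq C\sqrt\tau .
\]
Hence $(1+|c_-|)(A_\tau-A)\to0$ in $\mc H$ as $\tau\to0$. Since $(1+|c_-|)^{-1}\mc C_t\in\mc H$ by Lemma \ref{lem:C}, we have
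\[
\mc C_t(A)=\lim_{\tau\to0}\ \lim_{\lambda\downarrow0}\ \mc C_t(e^{\lambda c_-}A_\tau).
\]
By \eqref{planch} and \eqref{conj}, the pairing on the right equals
\[
\frac1{2\pi}\int_0^\infty\sum\psi(e^{-\tau E})\,\widehat{\mc C}_t(Q-ip,\lambda;\tilde\nu,\nu)\,A(\Psi_{Q+ip,\nu',\tilde\nu'})\,F_{Q+ip}^{-1}(\nu,\nu')F_{Q+ip}^{-1}(\tilde\nu,\tilde\nu')\,\dd p,
\]
where $E=2\Delta_{Q+ip}+|\nu|+|\tilde\nu|$.

For fixed $\tau$, the sum is finite and $p$ is bounded. Moreover $A(\Psi_{Q+ip,\nu',\tilde\nu'})=O(p)$, while Lemma \ref{lem:poles} gives $\widehat{\mc C}_t=O(p/(\lambda^2+p^2))$. The integrand is thus bounded, and we can let $\lambda\downarrow0$. By Proposition \ref{prop:coef}, the limit is the right side of \eqref{state} paired with $A$, with the extra factor $\psi(e^{-\tau E})$. Lemma \ref{lem:conv} allows us to let $\tau\to0$. Since $A$ is arbitrary, this proves \eqref{state}. \qed

\section{Proof of the bootstrap formula}\label{sec:boot}

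\subsection{Decomposition of the surface}

Let $(\Sigma,g)$ be a closed non-orientable surface with more than $\chi(\Sigma)$ marked points $x_i$. A \emph{building block} is a sphere with $h\in\{1,2,3\}$ holes and $3-h$ marked points. We choose cuts $\zeta_1,\dots,\zeta_L$ which divide $\Sigma$ into building blocks $\mc P_j$ and $k\geq0$ M\"obius strips. The strips are bounded by $\zeta_1,\dots,\zeta_k$.

We assume that $g$ is admissible and that the strips are isometric to $\M_{t_1},\dots,\M_{t_k}$. This can be arranged for every conformal structure and every topological decomposition. Indeed, one can use collars of the two-sided and one-sided geodesics of the hyperbolic metric on $\Sigma\setminus\{x_i\}$. Other metrics are then covered by Proposition \ref{glue}(1). As in \cite{GKRV2}, we assume the Seiberg bounds
\begin{equation}\label{seiberg}
\alpha_i<Q\ \text{ for all }i,\qquad \sum_{x_i\in\mc P_j}\alpha_i>Q\chi(\mc P_j)\ \text{ for all }j .
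\end{equation}

Orient each $\mc P_j$ arbitrarily. Parametrise each of its boundary circles by $\zeta_i$ or $\zeta_i\circ o$, whichever is incoming. We use two results of \cite{GKRV2}; see also \cite[Sections 9.3 and 10]{GRW}.

First, under \eqref{seiberg}, one has $\mc A_{\mc P_j}\in(e^{\delta c_-}\mc H)^{\otimes h}$ for small $\delta>0$. Second, for $\beta_1,\dots,\beta_h\in Q+i\R$,
\begin{equation}\label{pants}
\mc A_{\mc P_j}\Big(\bigotimes_{l=1}^h\Psi_{\beta_l,\nu_l,\tilde\nu_l}\Big)
=C_{\mc P_j,g}(\boldsymbol\Delta)\,C^{\rm DOZZ}_{\gamma,\mu}(\beta_1,\beta_2,\beta_3)\,
\omega(\mc P_j,\boldsymbol\Delta,\boldsymbol\nu)\,\overline{\omega(\mc P_j,\boldsymbol\Delta,\tilde{\boldsymbol\nu})}.
\end{equation}
Here $\beta_{h+1},\dots,\beta_3$ are the weights of the marked points, and $\boldsymbol\Delta=(\Delta_{\beta_l})_{l\le3}$. The factor $C_{\mc P_j,g}>0$ is explicit. The coefficient $\omega$ is the polynomial in $\boldsymbol\Delta$ determined by the holomorphic Ward identities and by $\omega(\mc P_j,\boldsymbol\Delta,\emptyset)=1$. Its complex conjugate is the corresponding coefficient of the block with the opposite orientation.

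\subsection{Conformal blocks and bootstrap}

Let $\Sigma^\#$ be the orientation double of $\Sigma$. Each $\mc P_j$ has two lifts to $\Sigma^\#$, with coefficients $\omega$ and $\bar\omega$. Each cut $\zeta_i$ with $i>k$ has two lifts. Each strip $\M_{t_i}$ lifts to an annulus which joins the two lifts of the adjacent block. Since $x^*=-1/\bar x$, the incoming coordinates $y,y'$ of these two lifts are related in the annulus by $yy'=-e^{-2t_i}$.

For ${\bf p}\in\R_+^L$, assign the conformal weight $\Delta_{Q+ip_i}$ to the lifts of $\zeta_i$. We define $\mc F_{\bf p}^\#(\boldsymbol\alpha)$ by contracting the coefficients of all the lifted blocks, as follows:
\begin{itemize}
\item along each lift of $\zeta_i$ with $i>k$, we use the form $F^{-1}_{Q+ip_i}$;
\item along the lift of $\M_{t_i}$, we use $(-e^{-2t_i})^nF^{-1}_{Q+ip_i}$ at level $n$.
\end{itemize}
This is a series indexed by $2L-k$ levels. It is the normalised conformal block of $\Sigma^\#$, with equal weights on curves exchanged by the involution.

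The product of structure constants $\boldsymbol\rho(\boldsymbol\alpha,{\bf p})$ has one DOZZ factor for each $\mc P_j$, and one factor $U(Q-ip_i)$ for each $i\leq k$. In the DOZZ factors, a marked point contributes its weight. A cut with $i\leq k$ contributes $Q+ip_i$. A cut with $i>k$ contributes $Q+ip_i$ on one side and $Q-ip_i$ on the other. Finally, set
\[
C_{\Sigma,g}(\boldsymbol\alpha,{\bf p})=\prod_jC_{\mc P_j,g}(\boldsymbol\Delta_j)\ \prod_{i=1}^ke^{t_i(c_{\rm L}/12-2\Delta_{Q+ip_i})}.
\]

\begin{theorem}[\textbf{Conformal bootstrap}]\label{th:full}
Let $\gamma\in(0,2)$ and $\mu>0$, and assume \eqref{seiberg}. Then the series $\mc F_{\bf p}^\#(\boldsymbol\alpha)$ converges absolutely for almost every ${\bf p}$, and
\[
\Big\langle\prod_iV_{\alpha_i}(x_i)\Big\rangle_{\Sigma,g}
=\frac{2^{1-L/2}\pi^{1-L}}{(2\pi)^L}\int_{\R_+^L}C_{\Sigma,g}(\boldsymbol\alpha,{\bf p})\,\boldsymbol\rho(\boldsymbol\alpha,{\bf p})\,\mc F_{\bf p}^\#(\boldsymbol\alpha)\,\dd{\bf p},
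\]
the integral being absolutely convergent.
\end{theorem}

\begin{proof}
By Proposition \ref{glue}, the correlation function is $C_{\rm gluing}$ times the contraction of the $\mc A_{\mc P_j}$ with the states $e^{c_{\rm L}t_i/12}\mc C_{t_i}$.

First replace the $\mc C_{t_i}$ by arbitrary vectors $F_i\in e^{-\delta c_-}\mc H$. Pairing a block with these vectors leaves a tensor in a power of $e^{\delta c_-}\mc H$. Expand each remaining pairing with \eqref{planch}. By repeated use of Cauchy--Schwarz, the expansion converges absolutely, with bound $C\prod_i\|F_i\|_\delta$ (see \cite[Section 7]{GKRV2}).

If both sides of a cut belong to the same block, one first removes a thin flat cylinder along the cut, as in that reference. The trace then becomes a pairing of two Hilbert--Schmidt tensors, by Proposition \ref{known}(1). These estimates are unaffected by the unitary map $\tilde\varphi\mapsto\tilde\varphi\circ o$, so they hold for either type of gluing.

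By this bound and Theorem \ref{th:state}, we may substitute \eqref{state} for each $\mc C_{t_i}$ and exchange all sums and integrals. We then apply \eqref{pants}, and identify the contractions.

At a cut with $i>k$ there are two cases. If the orientations on the two sides are compatible, the two incoming parametrisations differ by $o$. By \eqref{conj}, the states inserted on the two sides are $\Psi_{Q-ip_i,\nu,\tilde\nu}$ and $\Psi_{Q+ip_i,\nu',\tilde\nu'}$. So $\omega$ is contracted with $\omega$, and $\bar\omega$ with $\bar\omega$.

If the orientations are not compatible, the parametrisations coincide and the first state is $\Psi_{Q-ip_i,\tilde\nu,\nu}$. Then $\omega$ on each side is contracted with $\bar\omega$ on the other. In both cases, this is exactly how the lifted blocks are glued in $\Sigma^\#$.

At a cut with $i\leq k$, formulas \eqref{defI} and \eqref{state} contract $\omega$ with $\bar\omega$ for the same block, through $(-e^{-2t_i})^nF^{-1}_{Q+ip_i}$. They also contribute the factor $e^{-2t_i\Delta_{Q+ip_i}}U(Q-ip_i)$.

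The contractions thus form $\mc F_{\bf p}^\#$, and the scalar factors form $C_{\Sigma,g}\boldsymbol\rho$. Finally, \eqref{seiberg} implies $0<\alpha_i<Q$, so $\boldsymbol\rho\neq0$ almost everywhere. Fubini's theorem gives the convergence of the block for almost every ${\bf p}$.
\end{proof}

\section{Special cases}\label{sec:special}

\subsection{Two points on the projective plane}

Let $\alpha_1,\alpha_2<Q$ with $\alpha_1+\alpha_2>Q$, and let $0<|z|<e^{-t}$. Let $\mc U$ be the amplitude of the flat unit disk with these weights at $0$ and $e^tz$, normalised as in \eqref{Psi}. The Girsanov transform used for \eqref{Yt} gives
\[
\langle V_{\alpha_1}(0)V_{\alpha_2}(z)\rangle_{\RP,\hat g}
=Z_\times\,e^{2t(\Delta_{\alpha_1}+\Delta_{\alpha_2})}(1+|z|^2)^{2\Delta_{\alpha_2}}\,\mc C_t(\mc U).
\]
Let $\mc F_p(x)=\sum_n\beta_n(p)x^n$ be the spherical four-point block with external weights $(\alpha_1,\alpha_2,\alpha_2,\alpha_1)$ and $\beta_0=1$. The holomorphic factorisation of \cite{GKRV1} gives
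\[
\mc U(I_n(p))=\tfrac12\,C^{\rm DOZZ}_{\gamma,\mu}(\alpha_1,\alpha_2,Q+ip)\,|e^tz|^{2(\Delta_{Q+ip}+n-\Delta_{\alpha_1}-\Delta_{\alpha_2})}\beta_n(p).
\]
By Theorem \ref{th:state}, for all $0<|z|<1$,
\begin{multline*}
\langle V_{\alpha_1}(0)V_{\alpha_2}(z)\rangle_{\RP,\hat g}
=\frac{Z_\times}{4\pi}(1+|z|^2)^{2\Delta_{\alpha_2}}\\
\times\int_0^\infty C^{\rm DOZZ}_{\gamma,\mu}(\alpha_1,\alpha_2,Q+ip)\,U(Q-ip)\,
|z|^{2(\Delta_{Q+ip}-\Delta_{\alpha_1}-\Delta_{\alpha_2})}\,\mc F_p(-|z|^2)\,\dd p .
\end{multline*}

\subsection{One point on the Klein bottle}

Let $0<\alpha<Q$. A Klein bottle with one marked point has two decompositions, each with a single building block, an annulus with one marked point.

In the first, both ends of the annulus are closed by M\"obius strips, and
\[
\boldsymbol\rho=C^{\rm DOZZ}_{\gamma,\mu}(Q+ip_1,\alpha,Q+ip_2)\,U(Q-ip_1)\,U(Q-ip_2).
\]
In the second, the two ends are glued to each other with a reversal of orientation, and
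\[
\boldsymbol\rho=C^{\rm DOZZ}_{\gamma,\mu}(Q+ip,\alpha,Q-ip).
\]
In both cases $\mc F^\#$ is a two-point block on the torus. Theorem \ref{th:full} shows that the resulting double and single integrals agree, up to the explicit Weyl factor of Proposition \ref{glue}(1). This is the sewing relation of the Klein bottle, and it links the crosscap constant \eqref{hikida} to the DOZZ formula.

\end{document}
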